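\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Energy maximizing patches of the generalized surface quasi-geostrophic equation have smooth boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a patch which locally maximizes the energy of the generalized surface quasi-geostrophic equation, under finitely many constraints, has a $C^\infty$ boundary. This holds for all $0<s<1$, with no assumption on the size, the symmetry or the initial regularity of the patch. For $s\le 1/2$, a range which includes the SQG equation, we also prove that every steady patch with a Lipschitz boundary is smooth. The corners known for the Euler equation are thus impossible in this range. As applications, co-rotating vortices obtained by energy maximization are classical patch solutions, and smooth travelling pairs exist outside the perturbative regime.
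\end{abstract}

\section{Introduction}

The subject of this paper is the generalized surface quasi-geostrophic equation
\begin{equation}\label{gSQG}\tag{gSQG}
\partial_t\vartheta+v\cdot\nabla\vartheta=0,\qquad v=-\nabla^\perp(-\Delta)^{-s}\vartheta,
\end{equation}
in the plane, with $0<s<1$. The value $s=1/2$ gives the SQG equation of geophysical fluid mechanics~\cite{CMT}, and $s=1$ would give the Euler equation. Throughout, we write
$$\alpha=2-2s,\qquad k(x)=|x|^{-\alpha},$$
so that $(-\Delta)^{-s}$ is the convolution with $c_sk$ for some $c_s>0$. A patch $\vartheta=\lambda\one_E$ rotates with angular velocity $\Omega$ when the function $c_s\lambda\,k\star\one_E+\frac\Omega2|x|^2$ is constant on each component of $\partial E$. Travelling patches satisfy the same condition with a linear term in place of the quadratic one.

Such solutions are built in two ways. Bifurcation and implicit function arguments give regular patches, close to discs or to unions of small discs~\cite{HH,CCG,HM,CQZZ1}. The variational method, developed for the Euler equation in~\cite{Tu,Bu}, maximizes the energy under constraints. It is not tied to a known solution, and it selects the patches that matter for stability. Godard-Cadillac, Gravejat and Smets~\cite{GGS} used it to construct $N$ co-rotating patches for every $0<s<1$; see also~\cite{CQZZ2}. Its drawback is that it only produces a measurable set of the form $E=\{\psi>0\}$, where $\psi$ is the stream function in the moving frame. For $s<1/2$, this identity even had to be taken in~\cite{GGS} as the definition of a solution. The difficulty is that $\psi$ is not Lipschitz when $s\le1/2$, and that its gradient might vanish on $\partial E$ when $s>1/2$.

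For $s=1$, this free boundary problem is the unstable obstacle problem. Monneau and Weiss~\cite{MW} proved that its local minimizers are regular. Other solutions may be singular. The singular points of rotating Euler patches are analyzed in~\cite{WZZ}, and patches with right-angle corners were recently constructed in~\cite{HTZ}. For $s<1$, Allen and Smit Vega Garcia~\cite{AG} obtained bounds on the dimension of the singular set and studied the stability of some symmetric solutions. To our knowledge, the smoothness of maximizers was not known for any $s<1$. We prove it here for all of them.

\medskip

Let us fix the setting. Inclusions between measurable sets are understood up to null sets, and $\partial E$ is the set of points whose neighbourhoods all meet both $E$ and its complement in positive measure. A function $\psi$ is a \emph{stream function} for $E$ in an open set $D$ if $\psi-k\star\one_{E\cap B}$ is smooth in $B$ for every disc $B\Subset D$. The pair $(E,\psi)$ is a \emph{steady patch} in $D$ if, in addition, $\psi=0$ on $\partial E\cap D$.

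We consider energies of the form
$$J(E)=\frac12\int_E\int_E K(x,y)\,dx\,dy+\int_Ef,\qquad K(x,y)=k(x-y)+K_0(x,y),$$
for sets $E\subset D$ of finite measure. Here $f\in C^\infty(D)$, the kernel $K_0\in C^\infty(D\times D)$ is symmetric, and $K_0$ and its derivatives in $x$ are bounded on $D'\times D$ for every $D'\Subset D$. The term $K_0$ accounts for symmetric images of the patch. Given $n\ge0$ functions $g_1,\dots,g_n\in C^\infty(D)$, we call $E$ a \emph{local maximizer} if there is $\delta>0$ such that $J(F)-J(E)\le0$ whenever
$$F\triangle E\Subset D,\qquad |F\triangle E|<\delta,\qquad \int g_i\,(\one_F-\one_E)=0\quad(1\le i\le n).$$
Only these differences of energies are used, and they are always finite. We write $K\one_E=\int_EK(\cdot,y)\,dy$.

\begin{Theo}\label{thm:max}
Let $0<s<1$ and let $E$ be a local maximizer. Assume that $g_1,\dots,g_n$ are linearly independent on $\partial E\cap D$.

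\noindent$(i)$ There are numbers $\mu_i$ such that $E=\{\psi>0\}$, where $\psi=K\one_E+f-\sum_i\mu_ig_i$. The pair $(E,\psi)$ is a steady patch in $D$.

\noindent$(ii)$ Near each point of $\partial E\cap D$, the set $E$ is, up to a rotation, the subgraph of a $C^\infty$ function.
\end{Theo}

Since any finite number of constraints is allowed, a singular steady patch has, in this sense, infinite Morse index. In the more singular half of the range, a weak geometric assumption can replace maximality.

\begin{Theo}\label{thm:lip}
Let $0<s\le1/2$ and let $(E,\psi)$ be a steady patch. If $E$ is the subgraph of a Lipschitz function near a point of $\partial E$, then this function is $C^\infty$ near that point. In particular, every rotating or travelling patch with a Lipschitz boundary is smooth.
\end{Theo}

Some assumption is needed in both theorems. For every $s$, the periodic checkerboard $\{\sin x_1\sin x_2>0\}$ is a steady patch by odd symmetry, and it has crossings. By~\cite{HTZ}, Theorem~\ref{thm:lip} is false for the Euler equation.

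We give two applications. The problem $(\mathcal P_\lambda)$ of~\cite{GGS} is to maximize the energy $\frac12\int\omega(-\Delta)^{-s}\omega$ among the $N$-fold symmetric functions $0\le\omega\le\lambda$ which vanish outside the $N$ rotated copies of
$$S=\big\{(r\cos\phi,r\sin\phi):\ \tfrac12\le r\le2,\ |\phi|\le\tfrac\pi{2N}\big\}$$
and satisfy $\int_S\omega=\int_S|x|^2\omega=1$.

\begin{Cor}\label{cor:rot}
For all $0<s<1$, $N\ge2$ and $\lambda>0$, every solution of $(\mathcal P_\lambda)$ is a patch whose boundary is smooth in the interior of $S$. In particular, the co-rotating vortices of~\cite[Theorem 1]{GGS} are bounded by finitely many disjoint smooth closed curves.
\end{Cor}

Next let $\Pi=\{x_2>0\}$ and $G(x,y)=c_s\big(k(x-y)-k(x-\bar y)\big)$, with $\bar y=(y_1,-y_2)$. For functions on $\Pi$ with $0\le\omega\le1$ and $\int\omega\le1$, set
$$\mathcal E(\omega)=\frac12\iint G(x,y)\omega(x)\omega(y),\qquad \mathcal P(\omega)=\int x_2\,\omega,\qquad W_*=\sup_{\omega\ne0}\frac{\mathcal E(\omega)}{\mathcal P(\omega)}.$$

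\begin{Cor}\label{cor:trav}
For $0<s<1$ and $0<W<W_*$, the functional $\mathcal E-W\mathcal P$ has a maximizer $\one_E$, and $\partial E\cap\Pi$ is smooth. If $s\ge1/2$, then $E\Subset\Pi$, $|E|=1$, and the odd extension of $\one_E$ is a pair of smooth patches travelling at speed $W$.
\end{Cor}

Our results are interior regularity statements. We do not address convexity or connectedness, the contact with $\partial D$, or non-maximizing patches when $s>1/2$.

\medskip

The plan of the proof is that of the theory of nonlocal minimal surfaces of Caffarelli, Roquejoffre and Savin~\cite{CRS}: blow-up, classification of cones and improvement of flatness. We use the extension of~\cite{CS} and a monotonicity formula of Weiss type~\cite{We}, as was done in~\cite{AG}, and higher regularity follows from the parameter trick of Angenent~\cite{An}. However, our problem corresponds to a perimeter of \emph{negative} order $-2s$, and two steps need new arguments.

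First, the energy in a disc of radius $R$ grows like $R^{2+2s}$. This is too fast for the argument by which Savin and Valdinoci~\cite{SV} exclude planar cones. We instead move the rays of a cone with weights that balance their normals, which eliminates the linear part of the stream function. Second, the linearized equation has order less than one, and is only logarithmic for SQG. We improve flatness by a direct comparison, in which the far field acts as a restoring force.

Section~\ref{sec:outline} states the intermediate results and derives the two theorems from them. Section~\ref{sec:details} contains the remaining proofs, and Appendix~\ref{app} two technical lemmas.

\section{Outline of the proofs of Theorems~\ref{thm:max} and~\ref{thm:lip}}\label{sec:outline}

We write $B_R$ for the disc of radius $R$ centred at the origin, $\HH=\{x_2<0\}$, and $\delta_h\varphi(t)=\varphi(t+h)-\varphi(t)$.

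\subsection{Quasi-maximal patches}

Set
$$\cI(u)=\iint k(x-y)u(x)u(y)\,dx\,dy,\qquad \|u\|_*=\sup\Big\{\int u\varphi:\ |\varphi|\le1,\ |\nabla\varphi|\le1\Big\}\le\|u\|_{L^1}.$$
Let $\psi$ be a stream function for $E$ in $D$. We call $(E,\psi)$ \emph{quasi-maximal} if every point of $D$ is the centre of a disc $B\Subset D$ such that, for some $\Lambda\ge0$,
\begin{equation}\label{eq:QM}
\frac12\cI(u)+\int\psi u\le\Lambda\|u\|_*^2
\end{equation}
for all $u$ vanishing outside $B$ with $0\le\one_E+u\le1$. This notion removes the constraints.

\begin{Lemma}\label{lem:QM}
Under the assumptions of Theorem~\ref{thm:max}, there are numbers $\mu_i$ for which $(E,\psi)$ is quasi-maximal. Any quasi-maximal pair satisfies $E=\{\psi>0\}$ and $|\{\psi=0\}|=0$, and is a steady patch.
\end{Lemma}

\subsection{Flat boundaries are smooth}

Fix a smooth, radial, non-increasing function $\chi\ge0$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. We split the kernel and the stream function as
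\begin{equation}\label{eq:split}
k^\flat=k\chi,\qquad k^\sharp=k-k^\flat,\qquad \psi^\flat=k^\flat\star(\one_E-\tfrac12),\qquad\psi^\sharp=\psi-\psi^\flat.
\end{equation}
The near field $\psi^\flat$ is bounded and non-decreasing with respect to $E$, and the far field $\psi^\sharp$ is smooth. If $E$ is the subgraph of a Lipschitz function $\varphi$ in the unit disc centred at $(t,\varphi(t))$, integration along vertical lines gives
\begin{equation}\label{eq:N}
\psi^\flat(t,\varphi(t))=\cN\varphi(t):=\int_{-1}^1F\Big(h,\frac{\delta_h\varphi(t)}{|h|}\Big)|h|^{1-\alpha}dh,\qquad F(h,p)=\int_0^p\frac{\chi(h,hq)}{(1+q^2)^{\alpha/2}}\,dq.
\end{equation}
The function $F$ is smooth and odd in $p$. Hence
\begin{equation}\label{eq:L}
\cN\varphi=-L\varphi+O(\|\varphi'\|_\infty^3),\qquad L\varphi(t):=-\int\chi(h,0)\,\delta_h\varphi(t)\,|h|^{-\alpha}dh.
\end{equation}
We rescale about the origin by setting
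$$E_r=E/r,\qquad\psi_r=r^{-2s}\psi(r\,\cdot),\qquad\Psi_r=(\psi_r)^\sharp.$$
Near a flat boundary, the far field is almost independent of $x_1$ and decreases in $x_2$.

\begin{Lemma}\label{lem:far}
Let $0<\gamma<\min\{1,\alpha\}$, $0<r\le1/4$ and $\eps=r^\gamma$. Let $\psi$ be a stream function for $E$ in $B_3$, with $|\nabla^j\psi^\sharp|\le A$ in $B_1$ for $2\le j\le4$. Assume that
$$(E\triangle\HH)\cap B_2\subset\{|x_2|\le A(r+|x|)^{1+\gamma}\}.$$
Then, for $|x|<1/r$ and $2\le j\le4$,
\begin{equation}\label{eq:far}
|\nabla^j\Psi_r(x)|\le C,\qquad|\partial_1\nabla^{j-1}\Psi_r(x)|\le C\eps(1+|x|)^{1+\gamma}.
\end{equation}
If moreover $s\le1/2$ and $\partial_2\psi^\sharp(0)\le A$, then $m:=-\partial_2\Psi_r(0)\ge m_0$ for $r\le r_0$. The positive constants $C$, $m_0$ and $r_0$ depend only on $s$, $\gamma$ and $A$.
\end{Lemma}

The next two results do not use maximality.

\begin{Prop}\label{prop:flat}
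Let $s\le1/2$ and $A>0$. There is $\delta>0$ with the following property. Let $(E,\psi)$ be a steady patch in $B_4$ such that $0\in\partial E$ and $(E\triangle\HH)\cap B_4\subset\{|x_2|\le\delta\}$. Assume that
$$|\nabla^j\psi^\sharp|\le A\quad\text{and}\quad\nu\cdot\nabla\psi^\sharp\le A\quad\text{in }B_2,$$
for $2\le j\le4$ and all unit vectors $\nu$ with $|\nu-e_2|\le1/2$. Then $E$ is the subgraph of a $C^{1,1/2}$ function near the origin.
\end{Prop}

\begin{Prop}\label{prop:smooth}
Let $0<s<1$. Let $(E,\psi)$ be a steady patch which, near $0\in\partial E$, is the subgraph of a $C^{1,\gamma}$ function, $\gamma>0$. If $s>1/2$, assume that the outer normal derivative of $\psi$ at $0$ is negative. Then $\partial E$ is $C^\infty$ near the origin.
\end{Prop}

\subsection{Blow-up limits and maximal cones}

Let $(E,\psi)$ be a steady patch near $0\in\partial E$, and write $\psi=k\star\one_{E\cap B_\rho}+f$ in a small disc $B_\rho$. Up to a constant,
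\begin{equation}\label{eq:Psir}
\Psi_r=k^\sharp\star\one_{E_r\cap B_{\rho/r}}+r^{-2s}f(r\,\cdot).
\end{equation}
We call $P(r)=\nabla\Psi_r(0)$ the \emph{slope} at scale $r$. Since $\nabla^jk^\sharp$ is integrable for $j\ge2$, the near field is bounded and $\psi_r(0)=0$, we have
\begin{equation}\label{eq:basic}
|\psi_r(x)-P(r)\cdot x|+|\nabla\Psi_r(x)-P(r)|+\sum_{j=2}^4|\nabla^j\Psi_r(x)|\le C_R\qquad\text{in }B_R,
\end{equation}
for any $R$ and all small $r$. If $s<1/2$, then $\nabla k^\sharp$ is integrable as well, and the slopes are bounded as $r\to0$. If $s>1/2$, then $\psi\in C^{1,2s-1}$ and $P(r)=r^{1-2s}\nabla\psi(0)+O(1)$.

We call the patch \emph{stationary} at $0$ if, for some small $\rho$, the following holds. For every smooth function $\zeta$, constant near $0$ and supported in $[0,\rho/2)$,
\begin{equation}\label{eq:stat}
\frac12\cI(u_t)+\int\psi u_t\le o(|t|),\qquad\text{where }u_t=\one_{\Phi_t(E)}-\one_E,\quad\Phi_t(x)=(1+t\zeta(|x|))x.
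\end{equation}
A change of variables gives $\|u_t\|_*\le C|t|$, so quasi-maximal pairs are stationary.

\begin{Lemma}\label{lem:blowup}
Assume that the patch is stationary at $0$ and that its slopes are bounded. Along some sequence $r\to0$, we have $\psi_r\to\psi_0$ locally uniformly and $\one_{E_r}\to\vartheta_0$ weakly-$*$. The limits are homogeneous of degrees $2s$ and $0$ respectively, and
\begin{equation}\label{eq:hess}
\nabla^2\psi_0^\sharp=\nabla^2k^\sharp\star\vartheta_0,\qquad\text{where }\psi_0^\sharp=\psi_0-k^\flat\star(\vartheta_0-\tfrac12).
\end{equation}
If $(E,\psi)$ is quasi-maximal, then $\vartheta_0=\one_{E_0}$ with $E_0=\{\psi_0>0\}$, and $(E_0,\psi_0)$ satisfies~\eqref{eq:QM} in every disc with $\Lambda=0$.
\end{Lemma}

In the last case we call $(E_0,\psi_0)$ a \emph{maximal cone}. By homogeneity, \eqref{eq:hess} remains true when $\chi$ is replaced by $\chi(\cdot/\ell)$ for any $\ell>0$.

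\begin{Lemma}\label{lem:regular}
Let $(E,\psi)$ be quasi-maximal near $0\in\partial E$. Then $E$ is a smooth subgraph near the origin in each of the following cases.

\noindent$(i)$ The slopes are unbounded.

\noindent$(ii)$ The slopes are bounded, and a cone $E_0$ given by Lemma~\ref{lem:blowup} is invariant under the translations in some direction.
\end{Lemma}

The central step is the following classification.

\begin{Prop}\label{prop:cones}
Let $0<s<1$. If the boundary of a maximal cone is a finite and non-empty union of rays, then the cone is a half-plane.
\end{Prop}

\subsection{Proof of Theorem~\ref{thm:max} completed}

Lemma~\ref{lem:QM} gives $(i)$. For $(ii)$, place the origin at a point of $\partial E\cap D$. By Lemma~\ref{lem:regular}$(i)$, we may assume that the slopes are bounded. Let $(E_0,\psi_0)$ be a maximal cone given by Lemma~\ref{lem:blowup}. It is itself quasi-maximal.

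Let $z\ne0$ be a point of $\partial E_0$. The set $(E_0-z)/r$ is invariant under the maps $x\mapsto x+t(z+rx)$ for $t>-1/r$. Hence any blow-up limit of $E_0$ at $z$ is invariant under the translations along $z$. One of the two cases of Lemma~\ref{lem:regular} therefore applies at $z$, and $\partial E_0$ is a smooth curve near $z$. By compactness of the circle, $\partial E_0$ consists of finitely many rays. By Proposition~\ref{prop:cones}, the set $E_0$ is a half-plane, the plane or empty. We conclude with Lemma~\ref{lem:regular}$(ii)$. \qed

\subsection{Proof of Theorem~\ref{thm:lip}}

Let $E=\{x_2<u(x_1)\}$ near the origin, with $u$ Lipschitz and $u(0)=0$. It suffices to check that some $E_r$ satisfies the assumptions of Proposition~\ref{prop:flat} after a rotation. Proposition~\ref{prop:smooth} then applies.

Assume first that $s=1/2$. The measure $-\partial_2\one_E$ is the image of $dx_1$ on the graph. So~\eqref{eq:Psir} gives $P(r)\cdot e_2\le-c\log(1/r)+C$. By~\eqref{eq:basic}, the set $\partial E_r\cap B_4$ lies in the strip $\{|P(r)\cdot x|\le C\}$. For small $r$, the interior point $-2e_2$ and the exterior point $2e_2$ are on opposite sides of this strip. We rotate $-P(r)/|P(r)|$ to $e_2$. By~\eqref{eq:basic}, the assumptions then hold with $A$ fixed and $\delta=C/|P(r)|\to0$.

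Assume now that $s<1/2$, so that the slopes are bounded and $\psi\in C^{2s}$. The function $u_t$ in~\eqref{eq:stat} is supported within distance $C|t|$ of $\partial E$, on a set of area $O(|t|)$. Thus $\int\psi u_t=O(|t|^{1+2s})$ and $\cI(u_t)=O(|t|^{1+s})$, and the patch is stationary. Along a subsequence of the sequence in Lemma~\ref{lem:blowup}, the graphs $\partial E_r$ converge locally uniformly. The limit is a sector $E_0$, and $\psi_0=0$ on its boundary.

Let $\mathbf e_1,\mathbf e_2$ be the directions of its two rays, and $\nu_1,\nu_2$ the outer normals. Since $\alpha>1$, \eqref{eq:hess} and the divergence theorem give
$$\nabla\psi_0^\sharp(x)=c-\sum_{i=1}^2\nu_i\int_0^\infty k^\sharp(x-\rho\mathbf e_i)\,d\rho.$$
Far from the rays, $\nabla\psi_0^\sharp=\nabla\psi_0$ is homogeneous of negative degree, so $c=0$. Far from the vertex, both $\psi_0$ and $\psi_0^\flat$ vanish on the first ray. Hence $\mathbf e_1\cdot\nabla\psi_0^\sharp=0$ there, which forces $\nu_2\cdot\mathbf e_1=0$. So $E_0$ is a half-plane, and the sets $E_r$ become arbitrarily flat. The bounds on the far field follow from~\eqref{eq:basic}. \qed

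\section{Details of the proofs}\label{sec:details}

\subsection{Proof of Lemma~\ref{lem:QM}}

Let $Y\in C_c^\infty(D,\RR^2)$. By a change of variables, the energy and the constraints of $(\mathrm{id}+tY)(E)$ are smooth in $t$. Let $\delta J(Y)$ and $\delta g_i(Y)=\int_E\dv(g_iY)$ be their derivatives at $t=0$.

Fix $x_0\in D$. We claim that there are a disc $B'\Subset D$ centred at $x_0$ and fields $Y_1,\dots,Y_n$ supported in $D\setminus\overline{B'}$ such that $\delta g_i(Y_j)=\delta_{ij}$. Otherwise, for each $B'$, some non-trivial combination $g$ of the $g_i$ satisfies $g\nabla\one_E=0$ in $D\setminus\overline{B'}$. The spaces of such combinations decrease with the radius, so one $g$ vanishes on $(\partial E\cap D)\setminus\{x_0\}$. As $\partial E$ has no isolated point, this contradicts the independence assumption.

Set $\mu_j=\delta J(Y_j)$ and $\Phi_t=\mathrm{id}+\sum t_jY_j$. For any field $Y$, the Lagrange multiplier rule applied to the maps $\Phi_t+\tau Y$ gives $\delta J(Y)=\sum\mu_j\,\delta g_j(Y)$. Hence the $\mu_j$ do not depend on $x_0$.

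Let $B$ be a much smaller disc centred at $x_0$, and let $u=\one_F-\one_E$ vanish outside $B$. The inverse function theorem provides $t_j=-\int g_ju+O(\|u\|_*^2)$ such that $\Phi_t(F)$ satisfies the constraints. The set $\Phi_t(F)\triangle E$ has small measure, and $\Phi_t$ is the identity on $B'$. Therefore
$$0\ge J(\Phi_t(F))-J(E)=\sum_j\mu_jt_j+O(|t|^2)+\int u\,(K\one_{\Phi_t(E)}+f)+\frac12\iint K(x,y)u(x)u(y).$$
Near $B$ we have $K\one_{\Phi_t(E)}-K\one_E=O(|t|)$ in $C^1$, and the contribution of $K_0$ to the last integral is $O(\|u\|_*^2)$. This proves~\eqref{eq:QM} for such $u$. The general case follows by weak-$*$ density, since both sides of~\eqref{eq:QM} are weakly-$*$ continuous.

For later use, we prove the last statement with $\one_E$ replaced by any function $0\le\vartheta\le1$. Test~\eqref{eq:QM} with $u=-t\vartheta\one_Z$ and with $u=t(1-\vartheta)\one_Z$, where $Z\subset B$. Letting $t\to0$ shows that $\vartheta=1$ on $\{\psi>0\}$ and $\vartheta=0$ on $\{\psi<0\}$. Now take $t=1$, and let $Z$ be the intersection of $\{\psi=0\}$ with a disc of small radius $\rho$. Then $\cI(u)\ge(2\rho)^{-\alpha}\|u\|_{L^1}^2$, so both test functions vanish and $|Z|=0$. Finally, $\psi=0$ on $\partial E$ by continuity. \qed

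\subsection{Proof of Lemma~\ref{lem:far}}

We have
$$\Psi_r=r^{-2s}\psi^\sharp(r\,\cdot)+\kappa\star(\one_{E_r}-\tfrac12),\qquad\kappa=k\,(\chi(r\,\cdot)-\chi).$$
The kernel $\kappa$ is non-negative, is supported in $B_{1/r}$, equals $k$ for $1\le|z|\le1/(2r)$, and satisfies $|\nabla^j\kappa(z)|\le C(1+|z|)^{-\alpha-j}$. The derivatives of order $j\ge2$ of the first term are at most $Ar^\alpha\le A\eps$. This gives the first bound in~\eqref{eq:far}.

The function $\kappa\star(\one_\HH-\frac12)$ depends only on $x_2$, so it remains to estimate the contribution of
$$\Sigma=(E_r\triangle\HH)\cap B_{2/r}\subset\{|z_2|\le A\eps(1+|z|)^{1+\gamma}\}.$$
The part of $\Sigma$ where $|z|\le2(1+|x|)$ lies in a horizontal strip of width $C\eps(1+|x|)^{1+\gamma}$. The part where $|z|\sim2^n$ has area at most $C\eps2^{n(2+\gamma)}$. Since $\gamma<\alpha$, we get $\int_\Sigma|\nabla^j\kappa(x-z)|\,dz\le C\eps(1+|x|)^{1+\gamma}$ for $j\ge2$. This is the second bound.

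The same decomposition, with $j=1$ and $x=0$, gives
$$m\ge-Ar^{\alpha-1}+2\int_1^{1/(2r)}h^{-\alpha}dh-Cr^\gamma\int_{1/2}^{1/r}h^{\gamma-\alpha}dh.$$
As $r\to0$, the right-hand side tends to $2/(\alpha-1)$ if $\alpha>1$, and to $+\infty$ if $\alpha=1$. \qed

\subsection{Proof of Proposition~\ref{prop:flat}}

\emph{Step 1: reduction to one scale.} Say that $E$ is flat at scale $\rho$ at $x_0$ if, for some unit vector $\nu_\rho$, it coincides in $B(x_0,\rho)$ with $\{(x-x_0)\cdot\nu_\rho<0\}$ outside the strip $\{|(x-x_0)\cdot\nu_\rho|\le\rho^{3/2}\}$. If this holds at all scales between $\rho$ and $\rho'\ge\rho$, comparing consecutive dyadic scales gives $|\nu_\rho-\nu_{\rho'}|\le C\sqrt{\rho'}$. We will find small numbers $\theta$ and $r_*$ with the following property:
\begin{quote}
if $x_0\in\partial E\cap B_1$, $r\le r_*$, $E$ is flat at $x_0$ at all scales in $[r,2]$, and $|\nu_r-e_2|\le1/2$, then $E$ is flat at $x_0$ at scale $\theta r$.
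\end{quote}
This suffices. Take $2\delta=(\theta r_*)^{3/2}$. Then $E$ is flat at all scales in $[\theta r_*,2]$ with $\nu_\rho=e_2$. By induction it is flat at all scales, with $|\nu_\rho-e_2|\le C\sqrt{r_*}$. The limit $\nu(x_0)$ of the $\nu_\rho$ satisfies $|(x-x_0)\cdot\nu(x_0)|\le C|x-x_0|^{3/2}$ for $x\in\partial E\cap B_1$. So $\partial E$ is a $C^{1,1/2}$ graph near the origin.

\emph{Step 2: touching the boundary.} Move $x_0$ to $0$ and $\nu_r$ to $e_2$. By Step 1, Lemma~\ref{lem:far} applies with $\gamma=1/2$, $\eps=\sqrt r$ and a fixed constant in place of $A$. Let $R\ge6$. Below, $C$ is independent of $R$, $r$ and $m$, and $\eps$ is small in terms of $R$.

For $|t|\le R$, let $u^+(t)$ and $u^-(t)$ be the largest and the smallest $y\in[-2,2]$ such that $(t,y)\in\partial E_r$. These functions are upper and lower semicontinuous respectively, and $|u^\pm(t)|\le C\eps(1+|t|)^{3/2}$. Set $g(t)=\Psi_r(t,0)$. By~\eqref{eq:far},
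$$\Psi_r(t,u^\pm(t))=g(t)-mu^\pm(t)+O(C_R\eps^2),\qquad|g^{(j)}(t)|\le C\eps(1+|t|)^{3/2}\quad(2\le j\le4).$$
Suppose that a smooth function $\varphi$ touches $u^+$ from above at $t$ on $[t-1,t+1]$, with $|\varphi'|\le C_R\eps$ on this interval. We have $\psi_r(t,u^+(t))=0$, and the near field at this point is at most $\cN\varphi(t)$. So~\eqref{eq:L} gives
\begin{equation}\label{eq:touch}
(m+L)\varphi(t)\le g(t)+C_R\eps^2.
\end{equation}
If $\varphi$ touches $u^-$ from below, then similarly $(m+L)\varphi(t)\ge g(t)-C_R\eps^2$.

Let $t_0\in\{0,2\}$. For a large constant $C_1$, the maximum of $u^+(t)-C_1\eps(t-t_0)^2$ on $[t_0-2,t_0+2]$ is attained in $I=[t_0-\frac12,t_0+\frac12]$. By~\eqref{eq:touch} and $m\ge m_0$, we have $g\ge-Cm\eps$ at that point. In the same way, $g\le Cm\eps$ at some point of $I$. By continuity, $|g|\le Cm\eps$ at some point of each of the two intervals $I$. The bound on $g''$ then yields
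$$|g(0)|+|g'(0)|\le Cm\eps.$$

\emph{Step 3: comparison with the linear solution.} Write $g(t)=g(0)+g'(0)t+\tilde g(t)$. Let $\zeta\in C_c^\infty(-2,2)$ be equal to $1$ on $[-1,1]$, and set
$$\varphi_0=\frac{g(0)+g'(0)t}m+(m+L)^{-1}\big(\zeta(\cdot/R)\,\tilde g\big).$$
As $L$ vanishes on affine functions, $(m+L)\varphi_0=g$ on $[-R,R]$. By Lemma~\ref{lem:op}$(i)$, we have $|\varphi_0^{(j)}(t)|\le C\eps(1+|t|)^4$ for $j\le2$. Let
$$M=\max_{|t|\le R}\big(u^+(t)-\varphi_0(t)-C_2\eps R^{-2}t^6\big).$$
For a large constant $C_2$, the bracket is negative when $|t|\ge R-1$. So if $M>0$, we can apply~\eqref{eq:touch} to $\varphi_0+M+C_2\eps R^{-2}t^6$ at a maximum point. Since $(m+L)t^6\ge m_0t^6-C(1+t^4)\ge-C$, we obtain $mM\le C\eps R^{-2}+C_R\eps^2$. Arguing in the same way for $u^-$, we find
$$|u^\pm(t)-\varphi_0(t)|\le C\eps R^{-2}+C_R\eps^2\qquad\text{for }|t|\le1.$$
Since $u^-(0)\le0\le u^+(0)$, the same bound holds for $|\varphi_0(0)|$. Hence
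$$|u^\pm(t)-\varphi_0'(0)t|\le C\eps\theta^2+C\eps R^{-2}+C_R\eps^2\qquad\text{for }|t|\le\theta.$$
We choose $\theta$ small, then $R$ large, then $r_*$ small, so that the right-hand side is at most $\eps\theta^{3/2}$. This is flatness at scale $\theta r$. \qed

\subsection{Proof of Proposition~\ref{prop:smooth}}

We may assume that $\gamma<\min\{1,\alpha\}$. After a rotation and a dilation, $E$ is the subgraph of $u\in C^{1,\gamma}$ in $B_4$, with $u(0)=u'(0)=0$. For some $A$, Lemma~\ref{lem:far} applies for all small $r$. If $s\le1/2$, it gives $m\ge m_0$. If $s>1/2$, the same holds because $m=-r^{\alpha-1}\partial_2\psi(0)+O(1)\to+\infty$.

Let $w_0$ be the product of $u(r\,\cdot)/r$ with a fixed cutoff function equal to $1$ on $[-3,3]$, so that $\|w_0\|_{C^{1,\gamma}}\le C\eps$. We use the spaces $\mathcal X=C^{1,\beta}(\RR)$ and $\mathcal Y$ of Lemma~\ref{lem:op}, with $\beta=\gamma/2$. Let $\zeta$ be the cutoff function of the previous proof, and define near $0\in\mathcal X$
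$$\cG(w)=\cN w-mw+\zeta\,\big(\Psi_r(\cdot,w)+mw\big).$$
By~\eqref{eq:N} and steadiness, $\cG(w_0)$ vanishes on $[-1,1]$. Let $\xi\in C_c^\infty(-1,1)$ be equal to $1$ near $0$. For small $a$, set
$$T_a(t)=t+a\xi(t),\qquad\cG(a,w)=\cG(w\circ T_a^{-1})\circ T_a.$$
Since $T_a$ is the identity outside $[-1,1]$, we have
\begin{equation}\label{eq:param}
\cG(a,w_0\circ T_a)=\cG(w_0).
\end{equation}
Write $T_a(t+h)-T_a(t)=hd$, where $d=d(a,t,h)$ is smooth and close to $1$. The first term of $\cG(a,w)$ is
$$\int_{-2}^2F\Big(hd,\frac{\delta_hw(t)}{hd}\Big)d^{1-\alpha}\,T_a'(t+h)\,|h|^{1-\alpha}\sgn h\,dh.$$
By Lemma~\ref{lem:op}$(iii)$, the map $\cG$ is therefore $C^\infty$ near the origin of $\RR\times\mathcal X$, with values in $\mathcal Y$. Its derivative in $w$ at $(0,w_0)$ is
$$-(m+L)+\big(D\cN(w_0)-D\cN(0)\big)+\zeta\,\big(\partial_2\Psi_r(\cdot,w_0)+m\big).$$
The second term has norm $O(\eps)$. By~\eqref{eq:far}, the third is the multiplication by a function of size $O(\eps)$ in $\mathcal X$. By Lemma~\ref{lem:op}$(ii)$, the derivative is invertible for small $r$.

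The curve $a\mapsto w_0\circ T_a$ is continuous in $\mathcal X$, because $\beta<\gamma$. By~\eqref{eq:param} and the implicit function theorem, it is $C^\infty$ for small $a$. Evaluating it at $t=0$ shows that $a\mapsto w_0(a)$ is $C^\infty$ near $0$. \qed

\subsection{Proof of Lemma~\ref{lem:blowup}}

\emph{Step 1: the extension.} Let $f_1$ be the affine Taylor polynomial of $f$ at $0$, and let $q=f-f_1=O(|x|^2)$. For $X=(x,y)\in\RR^2\times\RR$, set
$$U(X)=\int_{E\cap B_\rho}\frac{dz}{(|x-z|^2+y^2)^{\alpha/2}}+f_1(x),\qquad d\sigma=|y|^{\alpha-1}dX.$$
Then $-\dv(|y|^{\alpha-1}\nabla U)=4\pi\one_{E\cap B_\rho}\delta_{y=0}$, see~\cite{CS}. Moreover,
\begin{equation}\label{eq:U}
U(x,y)=\psi(x)-q(x)-\Gamma_y\star\one_{E\cap B_\rho}(x),\qquad\Gamma_y(z)=k(z)-(|z|^2+y^2)^{-\alpha/2}.
\end{equation}
The kernel $\Gamma_y$ is positive, with integral $c|y|^{2s}$. Since the slopes are bounded, \eqref{eq:basic} gives $|U(X)|\le C|X|^{2s}$ near the origin.

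Let $V=U+Z$, where $Z$ has finite energy and is supported in the ball of radius $\rho$. Let $u=\one_F-\one_E$ vanish outside $B_\rho$. The extension of $k\star u$ has energy $4\pi\cI(u)$. Therefore
\begin{align*}
\int_{F\cap B_\rho}(V+q)-\int_{E\cap B_\rho}\psi-\frac1{8\pi}\int\big(|\nabla V|^2-|\nabla U|^2\big)d\sigma
&=\int\psi u+\int uZ-\frac1{8\pi}\int|\nabla Z|^2d\sigma\\
&\le\int\psi u+\frac12\cI(u).
\end{align*}
Extend $\Phi_t$ to $\RR^3$ by the same formula, and take $F=\Phi_t(E)$ and $V=U\circ\Phi_t^{-1}$. After a change of variables, the left-hand side is smooth in $t$. It vanishes at $t=0$ and is at most $o(|t|)$ by~\eqref{eq:stat}. Its derivative at $t=0$ thus vanishes:
\begin{equation}\label{eq:poho}
\int\big[(\alpha\zeta+|X|\zeta')|\nabla U|^2-2|X|\zeta'(\partial_rU)^2\big]d\sigma=8\pi\int_E\big[(2\zeta+|x|\zeta')\psi+\zeta\,x\cdot\nabla q\big].
\end{equation}

\emph{Step 2: monotonicity.} Let $\oint$ denote the integral on the sphere $\{|X|=r\}$ with the weight $|y|^{\alpha-1}$, and set
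$$I(r)=\int_{|X|<r}|\nabla U|^2d\sigma,\qquad Q(r)=\int_{E\cap B_r}\psi,\qquad H(r)=\oint U^2.$$
Let $\zeta$ tend to $\one_{[0,r]}$ in~\eqref{eq:poho}, and also test the equation of $U$ with $U$. For almost every $r$, we obtain
\begin{gather*}
r(I'-8\pi Q')=\alpha I-16\pi Q+2r\oint(\partial_rU)^2+O(r^4),\\
I-4\pi Q=\oint U\partial_rU+O(r^4),\qquad H'=\frac{1+\alpha}rH+2\oint U\partial_rU.
\end{gather*}
Combining these identities, the function $\mathcal W(r)=r^{-2-2s}(I-8\pi Q)-2s\,r^{-3-2s}H$ satisfies
$$\mathcal W'(r)=2r^{-4-2s}\oint(X\cdot\nabla U-2sU)^2+O(r^{1-2s}).$$
The bound $|U|\le C|X|^{2s}$ shows that $\mathcal W$ is bounded from below. Hence
\begin{equation}\label{eq:weiss}
\int_{|X|<\rho/4}|X|^{-4-2s}(X\cdot\nabla U-2sU)^2d\sigma<\infty.
\end{equation}

\emph{Step 3: the limit.} The far fields $\Psi_r$ are locally uniformly Lipschitz by~\eqref{eq:basic}, and the near fields are equicontinuous because $k^\flat\in L^1$. So $\psi_r\to\psi_0$ and $\one_{E_r}\to\vartheta_0$ along some sequence, and~\eqref{eq:hess} follows from~\eqref{eq:Psir}. By~\eqref{eq:U}, the functions $r^{-2s}U(r\,\cdot)$ converge to $U_0=\psi_0-\Gamma_y\star\vartheta_0$.

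The integrand in~\eqref{eq:weiss} is scale invariant. Hence $X\cdot\nabla U_0=2sU_0$ for $y\ne0$, so $U_0$ and $\psi_0$ are homogeneous of degree $2s$. Since $|y|^{-2s}(\psi_0-U_0)\to c\vartheta_0$ in $L^1_{\rm loc}$ as $y\to0$, the function $\vartheta_0$ is homogeneous of degree $0$.

Finally, assume that $(E,\psi)$ is quasi-maximal. After rescaling, the right-hand side of~\eqref{eq:QM} is at most $\Lambda r^\alpha\|u\|_{L^1}^2$. Let $u$ vanish outside $B_R$, with $0\le\vartheta_0+u\le1$. The functions $(\vartheta_0+u-\one_{E_r})\one_{B_R}$ are admissible for $E_r$ and converge weakly-$*$ to $u$. Thus $\frac12\cI(u)+\int\psi_0u\le0$. The end of the proof of Lemma~\ref{lem:QM} shows that $\vartheta_0=\one_{\{\psi_0>0\}}$. \qed

\subsection{Proof of Lemma~\ref{lem:regular}}

Recall that $E=\{\psi>0\}$. In case $(i)$, we have $s\ge1/2$. If $s>1/2$, then $\nabla\psi(0)\ne0$. So $\partial E$ is of class $C^{1,2s-1}$ near $0$, and Proposition~\ref{prop:smooth} applies. If $s=1/2$, choose $r$ such that $|P(r)|$ is large, and rotate $-P(r)/|P(r)|$ to $e_2$. By~\eqref{eq:basic}, the pair $(E_r,\psi_r)$ satisfies the assumptions of Proposition~\ref{prop:flat} with $A$ fixed and $\delta=C/|P(r)|$. We conclude with Proposition~\ref{prop:smooth}.

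In case $(ii)$, the set $E_0$ is empty, the plane or a half-plane. In the first two cases, \eqref{eq:hess} shows that $\psi_0$ is affine. This is impossible, since $\psi_0(0)=0$ while $\psi_0$ has a strict constant sign almost everywhere. So we may assume that $E_0=\HH$.

Away from $\partial\HH$, we apply~\eqref{eq:hess} at a scale $\ell<|x_2|$. The only non-zero entry of $\nabla^2\psi_0$ is
$$\partial_2^2\psi_0=\alpha x_2\int_\RR(h^2+x_2^2)^{-\alpha/2-1}dh=c\,\sgn(x_2)|x_2|^{-\alpha},\qquad c>0.$$
Euler's relation for homogeneous functions then gives
$$2s(2s-1)\psi_0=c\,\sgn(x_2)|x_2|^{2s}.$$
Since $\psi_0\le0$ for $x_2>0$, this forces $s<1/2$, and $\psi_0$ vanishes only on $\partial\HH$. By uniform convergence, $(E_r\triangle\HH)\cap B_4$ lies in arbitrarily thin strips along the sequence. Propositions~\ref{prop:flat} and~\ref{prop:smooth} apply. \qed

\subsection{Proof of Proposition~\ref{prop:cones}}

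Assume that $E_0$ is not a half-plane. Let $\mathbf e_j$ be the directions of its rays in cyclic order, $\nu_j$ the outer normals, and $\phi_{ij}\in(0,\pi]$ the angle between $\mathbf e_i$ and $\mathbf e_j$. There is an even number of rays, and $\nu_i\cdot\nu_j=(-1)^{i-j}\cos\phi_{ij}$. We fix a non-negative $\eta\in C_c^\infty(0,\infty)$. In this proof, the splitting~\eqref{eq:split} is made with $\chi(\cdot/\ell)$, where $\ell$ is small in terms of $\eta$ and of the angles. Near the points $r\mathbf e_j$ with $r\in\operatorname{supp}\eta$, the near field is then that of a half-plane. In particular, $\psi_0^\flat$ and $\psi_0^\sharp$ both vanish on these parts of the rays.

\emph{Step 1: the second variation.} Given weights $h_j\ge0$, move the point $r\mathbf e_j$ by $th_j\eta(r)\nu_j$. Let $u$ be the corresponding change of $\one_{E_0}$. We split the inequality $\frac12\cI(u)+\int\psi_0u\le0$ into its near and far parts.

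In the near part the rays do not interact. Consider one of them, displaced into the graph of $\varphi=th_j\eta$, and set $\Theta(h,z)=\int(z-w)_+k^\flat(h,w)\,dw$. Its contribution is $-\frac12$ times the change of $\iint k^\flat(x-y)\one_{E_0}(x)\one_{E_0^c}(y)$, that is,
$$-\frac12\iint\big[\Theta(r-\rho,\varphi(r)-\varphi(\rho))-\Theta(r-\rho,0)\big]\,dr\,d\rho.$$
The term linear in $\varphi$ vanishes by antisymmetry, and $0\le\partial_z^2\Theta\le|h|^{-\alpha}\one_{|h|<\ell}$. So the near part is $O(t^2\ell^{3-\alpha})$. The far part only involves smooth functions, and we expand it to second order in $t$. With $V_j(r)=-\nu_j\cdot\nabla\psi_0^\sharp(r\mathbf e_j)$, we obtain
\begin{equation}\label{eq:stab}
\sum_jh_j^2\int V_j\,\eta^2\,dr-\sum_{i,j}h_ih_j\iint k^\sharp(r\mathbf e_j-\rho\mathbf e_i)\,\eta(r)\eta(\rho)\,dr\,d\rho\ge-C\ell^{3-\alpha}.
\end{equation}

\emph{Step 2: the gradient on the rays.} By~\eqref{eq:hess} and the divergence theorem,
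$$\nabla\psi_0^\sharp(x)=c(|x|)-\sum_i\nu_i\int_0^\infty\big[k^\sharp(x-\rho\mathbf e_i)-(|x|+\rho)^{-\alpha}\big]d\rho,$$
for some vector $c(|x|)$ that depends only on $|x|$. With the function $b$ of Lemma~\ref{lem:angles}, this reads
\begin{equation}\label{eq:grad}
-\nabla\psi_0^\sharp(r\mathbf e_j)=-c(r)+v_\ell(r)\,\nu_j+r^{1-\alpha}\sum_{i\ne j}b(\phi_{ij})\,\nu_i,
\end{equation}
where $v_\ell(r)=\int_0^\infty[k^\sharp(r-\rho,0)-(r+\rho)^{-\alpha}]\,d\rho$.

\emph{Step 3: the choice of the weights.} We claim that there are weights, not all zero, such that
\begin{equation}\label{eq:weights}
\sum_jh_j^2V_j\le\big(v_\ell+a_*r^{1-\alpha}\big)\sum_jh_j^2\qquad\text{and}\qquad\sum_{i\ne j}h_ih_j\ge\sum_jh_j^2,
\end{equation}
where $a_*>0$ is the constant of Lemma~\ref{lem:angles}.

Suppose first that there are two rays. The normals are linearly independent, so there is a vector $e$ with $e\cdot\nu_1=1$ and $e\cdot\nu_2=-1$. Since $\nabla\psi_0^\sharp(r\mathbf e_j)=-V_j\nu_j$, we can multiply~\eqref{eq:grad} by $e$ for $j=1$ and by $-e$ for $j=2$. This gives $V_1+V_2=2v_\ell-2r^{1-\alpha}b(\phi_{12})$. As $b\ge0$, the weights $h_1=h_2=1$ satisfy~\eqref{eq:weights}.

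Suppose now that there are at least four rays. Then $0$ lies in the convex hull of the normals. Otherwise, some vector $e$ would satisfy $e\cdot\nu_j>0$ for all $j$. The signs of $e\cdot\mathbf e_j^\perp$ would then alternate, whereas a non-zero linear form changes sign only twice on the circle. We can therefore choose weights such that
$$\sum_jh_j^2\nu_j=0.$$
This removes $c(r)$ from $\sum h_j^2V_j$. Apply Lemma~\ref{lem:angles}$(i)$ to the rays on each side of the $j$-th one, noting that a ray opposite to it contributes $b(\pi)=0$. We get $\sum_{i\ne j}b(\phi_{ij})\,\nu_i\cdot\nu_j\le a_*$, which proves the first inequality in~\eqref{eq:weights}. The balance condition also gives $h_j^2\le\sum_{i\ne j}h_i^2$, hence $h_j\le\sum_{i\ne j}h_i$. This proves the second one.

\emph{Step 4: conclusion.} For $i\ne j$, we have $k^\sharp(r\mathbf e_j-\rho\mathbf e_i)\ge(r+\rho)^{-\alpha}$ on the support of $\eta(r)\eta(\rho)$. We insert this and~\eqref{eq:weights} in~\eqref{eq:stab}, divide by $\sum h_j^2$ and let $\ell\to0$. This yields
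$$\int_0^\infty\eta(r)\bigg\{a_*r^{1-\alpha}\eta(r)+\int_0^\infty\Big[\frac{\eta(r)-\eta(\rho)}{|r-\rho|^\alpha}-\frac{\eta(r)+\eta(\rho)}{(r+\rho)^\alpha}\Big]d\rho\bigg\}dr\ge0.$$
Take $\eta(r)=r^{-s}\zeta(T^{-1}\log r)$, where $\zeta\in C_c^\infty(\RR)$ is non-negative and non-zero, and substitute $\rho=r\tau$. The powers of $r$ combine into $dr/r$. Replacing $\zeta(T^{-1}\log r\tau)$ by $\zeta(T^{-1}\log r)$ causes a total error $O(1)$, since $\tau^{-s}|\log\tau|\,|1-\tau|^{-\alpha}$ is integrable. The two terms equal to $\pm a_*$ cancel. With the constant $c_*$ of Lemma~\ref{lem:angles}$(ii)$, we are left with
$$c_*T\|\zeta\|_{L^2}^2+O(1)\ge0.$$
Since $c_*<0$, this is false for large $T$. \qed

\subsection{Proof of Corollary~\ref{cor:rot}}

The energy is strictly convex, so a maximizer is an extreme point of the constraint set. As there are finitely many linear constraints, it has the form $\lambda\one_E$ on $S$. Let $D$ be the interior of $S$, and let $K(x,y)$ be the sum of $k(x-y')$ over the $N$ rotated copies $y'$ of $y$. Then $E$ is a local maximizer, with $f=0$, $g_1=1$ and $g_2=|x|^2$.

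If $g_1$ and $g_2$ are independent on $\partial E\cap D$, Theorem~\ref{thm:max} applies. Otherwise $\partial E\cap D$ lies on a circle centred at the origin, and it is either empty or a full arc of this circle in $D$. Finally, the patches of~\cite[Theorem 1]{GGS} are compactly contained in $D$ by~\cite[Proposition 2]{GGS}. \qed

\subsection{Proof of Corollary~\ref{cor:trav}}

The existence argument is classical, see for instance~\cite{AC} for the Euler equation. The supremum is positive since $W<W_*$, and $0\le G\omega\le C$ for all admissible $\omega$. So $\mathcal P$ is bounded along a maximizing sequence $(\omega_n)$. The kernel $G$ is a decreasing function of $|x_1-y_1|$. By the Riesz rearrangement inequality, we may take $\omega_n$ even and non-increasing in $|x_1|$.

The mass of $\omega_n$ in $\{x_2>R\}$ is then $O(1/R)$. If $|x_1|>R$, its mass within distance $\sqrt R$ of $x$ is $O(R^{-1/2})$, so that $G\omega_n(x)\le C(R^{-s/2}+R^{-\alpha/2})$. Hence $\mathcal E$ passes to the weak-$*$ limit, while $\mathcal P$ is lower semicontinuous. A maximizer therefore exists. By strict convexity, it has the form $\one_E$.

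We apply Theorem~\ref{thm:max} in $D=\Pi$, with the constraint $g_1=1$ if $|E|=1$ and with no constraint otherwise. It shows that $\partial E\cap\Pi$ is smooth and that $E=\{G\one_E-Wx_2>\mu\}$, where $\mu=0$ if $|E|<1$.

Dilate $E$ by a factor $1+t$, and remove a subset of area $((1+t)^2-1)|E|$ which shrinks to a point of $\partial E\cap\Pi$ as $t\to0^+$. The removal lowers the functional by at most $2\mu|E|t+o(t)$. By maximality,
$$(4-\alpha)\,\mathcal E(\one_E)-3W\mathcal P(\one_E)\le2\mu|E|.$$
If $s\ge1/2$, the left-hand side is positive, because $\alpha\le1$ and $\mathcal E(\one_E)>W\mathcal P(\one_E)$. So $\mu>0$ and $|E|=1$. The function $G\one_E$ is continuous on $\overline\Pi$ and vanishes on $\partial\Pi$ and at infinity, so $E\Subset\Pi$. Finally, $G\one_E-Wx_2$ is constant on $\partial E$, which is the equation of a pair travelling at speed $W$. \qed

\appendix
\section{Two technical lemmas}\label{app}

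The first lemma concerns the operators in~\eqref{eq:N} and~\eqref{eq:L}. For $0<\beta<1$ and $0<\tau\le1$, set $\varpi(\tau)=\int_\tau^2h^{-\alpha}dh$. Let $\mathcal X=C^{1,\beta}(\RR)$, and let $\mathcal Y$ be the space of continuous functions with finite norm
$$\|g\|_\infty+\sup_{0<\tau\le1}\frac{\|\delta_\tau^2g\|_\infty}{\tau^{1+\beta}\varpi(\tau)}.$$
Note that $\mathcal X\subset\mathcal Y$.

\begin{Lemma}\label{lem:op}
Let $m\ge m_0>0$. The bounds below do not depend on $m$.

\noindent$(i)$ If $g\in C_c^\infty(\RR)$ satisfies $|g^{(j)}(t)|\le(1+|t|)^4$ for $j\le4$, then $\varphi=(m+L)^{-1}g$ satisfies $|\varphi^{(j)}(t)|\le C(1+|t|)^4$ for $j\le2$.

\noindent$(ii)$ The operator $m+L$ is an isomorphism from $\mathcal X$ onto $\mathcal Y$, and its inverse has norm at most $C$.

\noindent$(iii)$ Let $\tilde F(a,t,h,p)$ be smooth, with all derivatives bounded for bounded $p$. Then
$$(a,w)\mapsto\int_{-2}^2\tilde F\Big(a,t,h,\frac{\delta_hw(t)}h\Big)|h|^{1-\alpha}\sgn h\,dh$$
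is $C^\infty$ from $\RR\times\mathcal X$ to $\mathcal Y$.
\end{Lemma}

\begin{proof}
We begin with $(iii)$. For $0<|h|\le2$, set
$$a_1(\tau)=\min\{\tau^\beta,\tau|h|^{\beta-1}\},\qquad a_2(\tau)=\min\{\tau^\beta,\tau^{1+\beta}/|h|\}.$$
Let $\mathcal Z_h$ be the space of functions $p(t)$ with finite norm
$$\|p\|_\infty+\sup_{0<\tau\le1}\Big(\frac{\|\delta_\tau p\|_\infty}{a_1(\tau)}+\frac{\|\delta_\tau^2p\|_\infty}{a_2(\tau)}\Big).$$
We have $\tau\le Ca_1$ and $a_1^2\le Ca_2$. So $\mathcal Z_h$ is a Banach algebra, and $(a,p)\mapsto\tilde F(a,\cdot,h,p(\cdot))$ is smooth with values in $\mathcal Z_h$, uniformly in $h$. The map $w\mapsto\delta_hw/h$ is bounded from $\mathcal X$ to $\mathcal Z_h$, also uniformly in $h$. We conclude with the inequality $\int_{-2}^2a_2(\tau)|h|^{1-\alpha}dh\le C\tau^{1+\beta}\varpi(\tau)$. In particular, $L=-D\cN(0)$ is bounded from $\mathcal X$ to $\mathcal Y$.

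The symbol of $m+L$ is $\mathfrak m(\xi)=m+\int\chi(h,0)(1-\cos h\xi)|h|^{-\alpha}dh$. It satisfies $\mathfrak m\ge m_0$, and $\mathfrak m(\xi)\ge c\,\varpi(1/|\xi|)\ge c'|\xi|^{\alpha-1}$ for $|\xi|\ge1$. Its derivative is a multiple of the Fourier transform of $\chi(h,0)h|h|^{-\alpha}$, which is a symbol of order $\alpha-2$. Hence
$$|(1/\mathfrak m)^{(j)}(\xi)|\le C_j(1+|\xi|)^{-j}/\mathfrak m(\xi)\qquad\text{for all }j\ge0.$$
It follows that $(1+\xi^2)^{-1}/\mathfrak m$ is the Fourier transform of a bounded and rapidly decreasing kernel. Convolving this kernel with $g-g''$ gives $(i)$.

For $g\in\mathcal Y$, the Littlewood--Paley block at frequency $2^n\ge1$ is bounded by $C2^{-n(1+\beta)}\varpi(2^{-n})\|g\|_{\mathcal Y}$. The multiplier $1/\mathfrak m$ acts on this block with norm at most $C/\varpi(2^{-n})$, and it acts boundedly on the low frequencies. This proves $(ii)$.
\end{proof}

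The second lemma contains the inequalities used for cones. For $0<\phi\le\pi$, set
$$b(\phi)=\int_0^\infty\big[(1-2\rho\cos\phi+\rho^2)^{-\alpha/2}-(1+\rho)^{-\alpha}\big]d\rho\ge0,\qquad a_*=\int_0^\infty\frac{\rho^{-s}\,d\rho}{(1+\rho)^\alpha}.$$

\begin{Lemma}\label{lem:angles}
$(i)$ If $0<\phi_1<\dots<\phi_n\le\pi$, then $\sum_{i=1}^n(-1)^ib(\phi_i)\cos\phi_i\le a_*/2$.

\noindent$(ii)$ We have
$$c_*:=\int_0^\infty\Big[\frac{1-\rho^{-s}}{|1-\rho|^\alpha}-\frac1{(1+\rho)^\alpha}\Big]d\rho=2\int_0^1\frac{1-\rho^{-s}}{(1-\rho)^\alpha}\,d\rho<0.$$
\end{Lemma}

\begin{proof}
Let $w(\phi)=b(\phi)\cos\phi$. Since $w(\pi)=0$, the sum in $(i)$ is a sum of increments of $w$ over disjoint intervals. It is therefore at most the positive variation of $w$. The function $w$ decreases on $(0,\pi/2]$. Write $b(\phi)=\tilde b(\cos\phi)$, where $\tilde b$ is increasing and convex, with $\tilde b(-1)=0$. The positive variation of $w$ on $[\pi/2,\pi]$ is at most
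$$\int_{-1}^0|t|\,\tilde b'(t)\,dt=\int_{-1}^0\tilde b(t)\,dt\le\frac12\,b(\pi/2).$$
By concavity of $t\mapsto t^{\alpha/2}$,
$$(1+\rho^2)^{-\alpha/2}-(1+\rho)^{-\alpha}\le(1+\rho)^{-\alpha}\frac{\alpha\rho}{1+\rho^2}.$$
Young's inequality gives $\alpha\rho^{1+s}\le(1-s^2)\rho^2+(1-s)^2\le1+\rho^2$. So $b(\pi/2)\le a_*$, which proves $(i)$.

For $(ii)$, shift the variable by $1$ in the term $(1+\rho)^{-\alpha}$, and change $\rho$ into $1/\rho$ on $(1,\infty)$. The difference between the two integrals in the statement becomes
$$\int_0^1\big[\rho^{\alpha-2}(1-\rho)^{-\alpha}-\rho^{\alpha-2}-(1-\rho)^{-\alpha}\big]d\rho.$$
If $\alpha=1$, the integrand is zero. Otherwise it is the derivative of $(\rho^{\alpha-1}-1)((1-\rho)^{1-\alpha}-1)/(\alpha-1)$, which vanishes at both endpoints.
\end{proof}

\end{document}
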